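# Shape Regular Orbit Elements and Symbolic Extensions of Smooth Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** A symbolic extension encodes the orbits of a dynamical system, without loss, by sequences over a finite alphabet. Downarowicz and Newhouse conjectured that every $C^r$ self-map of a compact manifold with $r\ge2$ has one. In this paper, existence is proved in every dimension and for every $r>1$, whether or not the map is invertible. The proof uses a notion of shape regularity, like that of curvilinear finite elements, for sets of orbit segments. A family of such sets is constructed whose members are uniformly bi-Lipschitz to subsets of Euclidean space. The cost of refining the family is bounded by a distortion metric built from singular values, and this cost is charged to the drop in the positive Lyapunov exponents. An explicit, though not sharp, bound on the entropy of the extension follows.

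## 1 Introduction

Finite entropy does not guarantee that a system can be encoded over a finite alphabet, because entropy may keep appearing at ever smaller scales. Smoothness limits this behavior. Every $C^\infty$ map has a symbolic extension [4, 11], while some $C^1$ diffeomorphisms have none [17]. Downarowicz and Newhouse [17] conjectured that $C^2$ smoothness suffices. The goals of this work are (i) to bound the small-scale entropy of a $C^{1+\alpha}$ map in terms of its derivative cocycle and (ii) to deduce that every such map has a symbolic extension.

The results apply to any compact forward invariant set of a $C^{1+\alpha}$ map of Euclidean space, and hence to self-maps of closed manifolds. No hyperbolicity or domination is assumed, and critical points are allowed. The strongest general results known to us cover maps in dimension at most two [8, 16] and diffeomorphisms in dimension three [10]. We settle the existence question only. A numerical bound on the entropy of the extension was also proposed in [17], and we do not obtain it.

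The method resembles the analysis of curved meshes by Engvall and Evans [18]. There, control of the Jacobian determinant is shown to be insufficient. A family of elements is instead certified by comparing each element with a straight one, through derivative bounds scaled by the element size. We do the same for sets of nearby orbit segments. Once these sets are shape regular, they can be subdivided at the same cost as cubes.

Section 2 fixes notation, and Section 3 reviews earlier work and states the results we quote. Section 4 contains three estimates for matrix products. Section 5 constructs the elements and proves their shape regularity (Theorem I). Section 6 derives a covering bound (Theorem II), an entropy bound (Theorem III), and the existence theorem (Theorem IV). Examples and concluding remarks follow in Sections 7 and 8.

## 2 Notation and Preliminaries

We collect here our conventions for matrices (§2.1), maps (§2.2), and extensions (§2.3).

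### 2.1 Matrices and Wedge Products

Vector norms are Euclidean and matrix norms are operator norms. The singular values of a $d\times d$ matrix $B$ are $\sigma_1(B)\ge\dots\ge\sigma_d(B)$. The ***lift*** of $B$ is the $2d\times2d$ matrix $\hat B=B\oplus I$. Its $d$ largest singular values are $\max(\sigma_i(B),1)$. For $1\le k\le d$ we set

$$\varphi_k(B)=\log\|\wedge^k\hat B\|=\sum_{i\le k}\log^+\sigma_i(B),\qquad \Phi(B)=\sum_{k=1}^d\varphi_k(B).$$

The function $\Phi$ is continuous and nonnegative, and $\Phi(BB')\le\Phi(B)+\Phi(B')$. If $\|B\|,\|B'\|\le L$ with $L\ge1$, then

$$\|\wedge^k\hat B-\wedge^k\hat B'\|\le dL^{d-1}\|B-B'\|.\tag{2.1}$$

A ***frame*** is a $2d\times d$ matrix $O$ with orthonormal columns $o_1,\dots,o_d$. We write $\omega_k(O)=o_1\wedge\dots\wedge o_k$.

### 2.2 Maps and Exponents

Fix $\alpha\in(0,1]$ and a nonempty compact set $X\subset\mathbb R^d$. A map $f$ from a neighborhood of $X$ to $\mathbb R^d$ is ***admissible*** if $f(X)\subset X$ and $Df$ is locally $\alpha$-Hölder. Iterates of an admissible map are admissible. Since $f|_X$ is Lipschitz, it has finite topological entropy.

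For an invariant probability measure $\mu$ on $X$, let $h(\mu)$ be its entropy and put

$$\Psi(\mu)=\lim_{N\to\infty}\frac1N\int\Phi(Df^N)\,d\mu=\inf_N\frac1N\int\Phi(Df^N)\,d\mu .$$

By Kingman's subadditive ergodic theorem, $\frac1N\Phi(Df^N(x))$ converges almost everywhere, and its limit has integral $\Psi(\mu)$. In terms of the Lyapunov exponents $\chi_1\ge\dots\ge\chi_d$,

$$\Psi(\mu)=\int\sum_{i=1}^d(d+1-i)\,\chi_i^+\,d\mu .$$

Thus $\Psi$ is bounded and respects the ergodic decomposition. Three constants are used throughout:

$$a=\frac{2d}{\alpha},\qquad b=a+2d-1,\qquad A=\frac{5d^2}{\alpha}.$$

### 2.3 Symbolic Extensions

Let $X_\infty=\bigcap_n f^n(X)$. This set carries every invariant measure, and it equals $X$ when $f(X)=X$. A ***symbolic extension*** of $(X,f)$ is a two-sided subshift over a finite alphabet, together with a continuous surjection onto $X_\infty$ that intertwines the shift with $f$. Its ***extension entropy function*** assigns to $\mu$ the supremum of the entropies of the invariant measures above $\mu$. An extension is ***principal*** if it preserves the entropy of every invariant measure.

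## 3 Literature Review

We first describe a related idea from finite elements (§3.1). We then state the tools we need from entropy theory (§3.2) and discuss what is known for smooth maps (§3.3).

### 3.1 Shape Regularity of Curved Elements

Ciarlet and Raviart [12] showed that a curved element of size $h$ behaves like a straight one if the $k$th derivatives of its parameterization are $O(h^k)$ and its Jacobian is controlled. Engvall and Evans [18] turned such conditions into a definition of shape regularity for families of rational elements, with associated distortion metrics. They lift each element to a space of higher dimension and compute its Jacobian there by wedge products.

Each of these features has a counterpart here: a lift, wedge products, a derivative bound scaled by size, and constants that are uniform over a family. No theorem of [18] is needed as an input. In dynamics, the use of rescaled derivative bounds goes back to Yomdin [24].

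### 3.2 Entropy Theory of Symbolic Extensions

Besides the ergodic theorems of Birkhoff, Kingman and Shannon–McMillan–Breiman, we use the following three results.

**Fact 1** (Boyle–Downarowicz [3]; Downarowicz–Huczek [15]). *A continuous surjection of a compact metric space with finite entropy has a principal extension that is a homeomorphism of a zero-dimensional compact metric space.*

**Fact 2** (Boyle–Downarowicz [3]; see also [14, Chapter 9]). *Consider a homeomorphism of finite entropy of a zero-dimensional compact metric space. Let $\mathcal Q_k$ be a refining sequence of finite clopen partitions with diameters tending to zero, and put $h_k(\nu)=h(\nu,\mathcal Q_k)$. Let $E$ be a bounded affine function on the invariant measures such that each $E-h_k$ is nonnegative and upper semicontinuous. Then $E$ is the extension entropy function of a symbolic extension.*

**Fact 3** (Katok [19]). *Let $\mu$ be ergodic for a continuous map $f$ of a compact metric space, and let $0<\beta<1$. Let $r(n,\delta)$ be the least number of $\delta$-balls, in the metric $\max_{0\le j<n}\operatorname{dist}(f^jx,f^jy)$, whose union has measure at least $\beta$. Then*
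$$h(\mu)=\lim_{\delta\to0}\liminf_{n\to\infty}\frac1n\log r(n,\delta).$$

### 3.3 Symbolic Extensions of Smooth Maps

For $C^\infty$ maps, the work of Yomdin [24] and Newhouse [23] led Buzzi [11] to prove asymptotic entropy expansiveness. This yields a principal symbolic extension [4]. For finite $r$, a principal symbolic extension need not exist [17].

The conjecture was proved for interval maps by Downarowicz and Maass [16]. Burguet proved it for $C^2$ surface diffeomorphisms [7] and then for $C^r$ surface maps with $r>1$ [8]. Burguet and Liao [10] treated diffeomorphisms in dimension three. In higher dimensions there are results under additional hypotheses, such as a two-dimensional center bundle [9] or distance from homoclinic tangencies [20]. Luo and Yang [21] studied the related question of upper semicontinuity of entropy for $C^{1+\alpha}$ diffeomorphisms.

We take from [7, 8, 16] the plan of bounding small-scale entropy by a drop in Lyapunov exponents. We also take from them the device of sorting orbits by integer sequences that record this drop, and from [8] the tracking of tangent directions along an orbit. The geometric arguments in these papers follow a single expanding direction. Two difficulties arise when there are several.

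1. **Unequal rates of expansion.** A set of nearby orbit segments becomes thin and curved, with very different widths in different directions. The cost of subdividing it must not depend on these widths or on the Lipschitz constant of the map.

2. **Accumulation of constraints.** Each past position must be known to a precision that increases with time. Refining the positions one by one incurs a cost that grows with the length of the orbit.

We resolve both by showing that $d$ coordinates control all past positions at once.

## 4 Estimates for Lifted Matrix Products

Let $B_0,B_1,\dots$ be $d\times d$ matrices and let $\Pi$ be a permutation matrix. As in the QR method for Lyapunov exponents [2], we define frames by

$$O_0=\frac1{\sqrt2}\begin{pmatrix}\Pi\\ \Pi\end{pmatrix},\qquad \hat B_jO_j=O_{j+1}T_j,\tag{4.1}$$

where $T_j$ is upper triangular with positive diagonal. The range of $O_j$ is $\{(B_{j-1}\cdots B_0v,\,v):v\in\mathbb R^d\}$, and $\hat B_j$ is injective on it. Hence (4.1) is well defined even if some $B_j$ is singular. This is the purpose of the lift.

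For $K\ge1$, we say that step $j$ is ***$K$-regular*** if

$$|(\wedge^k\hat B_j)\,\omega_k(O_j)|\ge K^{-1}\|\wedge^k\hat B_j\|\qquad(1\le k\le d).$$

If $\tau_1,\dots,\tau_d$ is the diagonal of $T_j$, then

$$(\wedge^k\hat B_j)\,\omega_k(O_j)=\tau_1\cdots\tau_k\;\omega_k(O_{j+1}).\tag{4.2}$$

**Theorem 4.1.** *If step $j$ is $K$-regular, then $T_j=\operatorname{diag}(\tau)\,U$, where $U$ is upper triangular with unit diagonal, and for $i<k$,*
$$\tau_k\le K^2\tau_i,\qquad |U_{ik}|\le K .$$

*Proof.* Let $s_1\ge s_2\ge\dots$ be the singular values of $\hat B_j$. By (4.2),
$$K^{-1}s_1\cdots s_k\le\tau_1\cdots\tau_k\le s_1\cdots s_k .$$
Dividing consecutive inequalities gives $K^{-1}s_k\le\tau_k\le Ks_k$, and the first bound follows.

The minor of $T_j=O_{j+1}^T\hat B_jO_j$ with rows $1,\dots,i$ and columns $1,\dots,i-1,k$ equals $\tau_1\cdots\tau_iU_{ik}$. Its modulus is at most $s_1\cdots s_i\le K\tau_1\cdots\tau_i$. ∎

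We next compare two sequences $(B_j)$ and $(B_j')$ started from the same $\Pi$. Put

$$\theta_j=\max_k|\omega_k(O_j)-\omega_k(O_j')|,\qquad e_j=\max_k\|\wedge^k\hat B_j-\wedge^k\hat B_j'\| .$$

Note that $\theta_0=0$.

**Theorem 4.2.** *We have $\|O_j-O_j'\|\le2\sqrt d\,\theta_j$. Suppose that $K\ge4$ and that step $j$ of $(B_j)$ is $(K/4)$-regular. Then*
$$\theta_{j+1}\le K(\theta_j+e_j).$$
*If also $\theta_j+e_j\le1/K$, then step $j$ of $(B_j')$ is $K$-regular.*

*Proof.* With $\omega_0=1$, the columns of a frame satisfy $\langle o_k,v\rangle=\langle\omega_k,\omega_{k-1}\wedge v\rangle$ for every vector $v$. Hence corresponding columns of $O_j$ and $O_j'$ differ by at most $2\theta_j$. This gives the first claim.

Fix $k$, and let
$$M=\|\wedge^k\hat B_j\|\ge1,\qquad \zeta=(\wedge^k\hat B_j)\,\omega_k(O_j),\qquad \zeta'=(\wedge^k\hat B_j')\,\omega_k(O_j').$$
Then $|\zeta|\ge4M/K$ and $|\zeta-\zeta'|\le M\theta_j+e_j\le M(\theta_j+e_j)$. By (4.2),
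$$|\omega_k(O_{j+1})-\omega_k(O'_{j+1})|=\left|\frac{\zeta}{|\zeta|}-\frac{\zeta'}{|\zeta'|}\right|\le\frac{2|\zeta-\zeta'|}{|\zeta|}\le K(\theta_j+e_j).$$
If $\theta_j+e_j\le1/K$, then $|\zeta'|\ge3M/K$, while $\|\wedge^k\hat B_j'\|\le M+e_j\le2M$. The last claim follows. ∎

The third estimate is the central one. It says that a suitably weighted sum of the vectors along a trajectory controls each of them. Given numbers $K_j\ge10$, define

$$W_j=\operatorname{diag}\big(K_j^{a+1},K_j^{a+3},\dots,K_j^{b}\big),\qquad K_{j,m}=K_jK_{j+1}\cdots K_{m-1},\qquad K_{m,m}=1 .$$

For $w_0\in\mathbb R^d$, set

$$w_{j+1}=T_jw_j,\qquad c_0=w_0,\qquad c_{j+1}=W_jc_j+w_{j+1}.\tag{4.3}$$

Adding the new vector to the old coordinates is suggested by Minty's parameterization of a monotone graph [22]. Here the triangular structure and the graded weights replace monotonicity.

**Theorem 4.3.** *If step $j$ is $K_j$-regular for all $j<m$, then*
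$$|w_j|\le2K_{j,m}^{-a}\,|c_m|\qquad(0\le j\le m).$$

*Proof.* We show by induction that $c_j=R_jP_jw_j$ for $j\le m$, where

* $P_j$ is diagonal, with nondecreasing entries that are at least $1$;
* $R_j$ is upper triangular with unit diagonal, and $\|R_j-I\|\le\frac12$.

For $j=0$, take $R_0=P_0=I$. Assume the claim for some $j<m$, write $K=K_j$, and factor $T_j$ as in Theorem 4.1. Since $w_j=U^{-1}\operatorname{diag}(\tau)^{-1}w_{j+1}$, we have $W_jc_j=R'P'w_{j+1}$, where

$$R'=W_jR_j\,(P_jU^{-1}P_j^{-1})\,W_j^{-1},\qquad P'=W_jP_j\operatorname{diag}(\tau)^{-1}.$$

Consecutive entries of $W_j$ have ratio $K^2$, and $\tau_{i+1}\le K^2\tau_i$. Hence the entries of $P'$ are positive and nondecreasing.

The matrix $R'$ is upper triangular with unit diagonal. To bound it, let $i<k$. Expanding $U^{-1}$ in powers of $U-I$ gives
$$|(U^{-1})_{ik}|\le K(1+K)^{k-i-1}\le(2K)^{k-i}.$$
Conjugation by $P_j$ does not increase these entries, because $P_j$ is nondecreasing. The entries of $R_j$ have modulus at most $1$, so the $(i,k)$ entry of $R_jP_jU^{-1}P_j^{-1}$ has modulus at most $2(2K)^{k-i}$. Conjugation by $W_j$ multiplies it by $K^{-2(k-i)}$. Therefore
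$$|R'_{ik}|\le2\,(2/K)^{k-i}.$$
All absolute row and column sums of $R'-I$ are then at most $4/(K-2)\le\frac12$, and so $\|R'-I\|\le\frac12$.

Now $c_{j+1}=(R'P'+I)w_{j+1}=R_{j+1}P_{j+1}w_{j+1}$, with
$$P_{j+1}=I+P',\qquad R_{j+1}=I+(R'-I)\,P'(I+P')^{-1}.$$
These matrices have the required properties, and the induction is complete.

It follows that $|w_j|\le2|c_j|$ for $j\le m$. For $j<m$ we then obtain
$$K_j^{a+1}|c_j|\le|W_jc_j|=|c_{j+1}-w_{j+1}|\le3|c_{j+1}|.$$
Thus $|c_j|\le K_j^{-a}|c_{j+1}|$, and the theorem follows by iteration. ∎

## 5 Shape Regular Families of Orbit Elements

We now apply these estimates to an admissible map $g$, writing $x_j=g^j(x)$. Choose $\varepsilon_0>0$, $L\ge1$ and $H>0$ such that, whenever $z\in X$ and $|x-z|\le\varepsilon_0$, the map $g$ is defined at $x$ and

$$\|Dg(x)\|\le L,\qquad\|Dg(x)-Dg(z)\|\le H|x-z|^\alpha .$$

Then fix a size $\varepsilon\in(0,\varepsilon_0]$ so small that the scaled derivative bound

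$$\eta:=dL^{d-1}H\,(2\varepsilon)^\alpha\le\frac1{9\sqrt d}\tag{5.1}$$

holds. The constants $L$ and $H$ affect the argument only through this choice.

Fix $n\ge1$. A ***type*** is a permutation matrix $\Pi$ together with numbers $K_0,\dots,K_{n-1}\ge10$. In this section we fix a type and a nonempty set $S\subset X$ satisfying two conditions.

**Cond. (S.1)** $\operatorname{diam}g^j(S)\le\varepsilon$ for $0\le j\le n$.

**Cond. (S.2)** For every $z\in S$ and $j<n$, step $j$ of the sequence $(Dg(z_j))$, started from $\Pi$, is $(K_j/4)$-regular.

Each pair $x,y\in S$ has its own sequence of secant matrices,

$$B_j(x,y)=\int_0^1Dg\big((1-s)x_j+sy_j\big)\,ds\qquad(j<n).$$

Let $O_j(x,y)$ and $T_j(x,y)$ be given by (4.1), and abbreviate $O_j(z,z)$ to $O_j(z)$. The lifted differences

$$v_j=(y_j-x_j,\;y_0-x_0)\in\mathbb R^{2d}$$

satisfy $v_{j+1}=\hat B_j(x,y)v_j$ exactly, and $v_0$ lies in the range of $O_0$. Hence $v_j=O_j(x,y)w_j$, where $w_{j+1}=T_j(x,y)w_j$. By Cond. (S.1),

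$$|y_j-x_j|\le|w_j|=|v_j|\le2\varepsilon .$$

Define $c_j$ by (4.3), and put

$$\rho_j(x,y)=|c_j| .$$

For $0\le m\le n$, an ***element of level $m$*** is a nonempty set $\Omega\subset S$ such that

$$\rho_j(x,y)\le\varepsilon K_j^{-b}\qquad\text{for all }x,y\in\Omega\text{ and all }j<m .$$

The set $S$ itself is an element of level $0$. Since every pair uses different frames, it is not evident that $\rho_m$ behaves like a distance. The next theorem shows that on an element it is a Euclidean distance, up to a factor independent of the level.

> **Theorem I.** *Let $\Omega$ be an element of level $m$. There is a map $\xi:\Omega\to\mathbb R^d$ such that, for all $x,y\in\Omega$:*
>
> 1. *step $j$ of $(B_j(x,y))$ is $K_j$-regular for every $j<m$;*
> 2. *$\rho_m(x,y)\le3\varepsilon$, and $|y_j-x_j|\le2\rho_m(x,y)$ for every $j\le m$;*
> 3. *$\frac12\rho_m(x,y)\le|\xi(y)-\xi(x)|\le\frac32\rho_m(x,y)$.*

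*Proof.* We argue by induction on $m$. Fix a reference point $z\in\Omega$.

*Sizes of the past images.* We claim that
$$\operatorname{diam}g^j(\Omega)\le2\varepsilon K_{j,m}^{-a}\qquad(j<m).\tag{5.2}$$
For $m=0$ there is nothing to prove. If $m\ge1$, then $\Omega$ is also an element of level $m-1$. By the induction hypothesis, Theorem 4.3 applies to every pair in $\Omega$ with $m-1$ in place of $m$. Together with $\rho_{m-1}\le\varepsilon K_{m-1}^{-b}\le\varepsilon K_{m-1}^{-a}$, it gives (5.2).

*Comparison of frames.* Let $x,y\in\Omega$. We apply Theorem 4.2 to the sequences $(Dg(z_j))$ and $(B_j(x,y))$. The segment from $x_j$ to $y_j$ lies within distance $\operatorname{diam}g^j(\Omega)\le\varepsilon_0$ of $z_j$. Since $a\alpha=2d$, inequalities (2.1), (5.1) and (5.2) yield
$$e_j\le\eta K_{j,m}^{-2d}\qquad(j<m).$$
We claim that also
$$\theta_j\le\eta K_{j,m}^{-2d}\qquad(j\le m).\tag{5.3}$$
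This holds for $j=0$. If it holds for some $j<m$, then Cond. (S.2) and Theorem 4.2 give
$$\theta_{j+1}\le2\eta K_jK_{j,m}^{-2d}=2K_j^{1-2d}\,\eta K_{j+1,m}^{-2d}\le\eta K_{j+1,m}^{-2d}.$$
This proves (5.3). For $j<m$ we now have $\theta_j+e_j\le2\eta K_j^{-2d}\le1/K_j$. The last part of Theorem 4.2 proves statement 1.

Theorem 4.3 now applies with $m$ itself, so that
$$|v_j|\le2K_{j,m}^{-a}\,\rho_m(x,y)\qquad(j\le m).\tag{5.4}$$
Moreover $\rho_0\le2\varepsilon$, and $\rho_m\le K_{m-1}^b\rho_{m-1}+|w_m|\le3\varepsilon$ if $m\ge1$. This proves statement 2.

*The reference coordinates.* Write $W_{j,m}=W_{m-1}\cdots W_j$ and $W_{m,m}=I$. Then $\|W_{j,m}\|=K_{j,m}^b$, and (4.3) gives
$$c_m=\sum_{j=0}^mW_{j,m}\,O_j(x,y)^Tv_j .$$
We define $\xi$ by freezing the frames at $z$:
$$\xi(x)=\sum_{j=0}^mW_{j,m}\,O_j(z)^T\begin{pmatrix}x_j\\ x_0\end{pmatrix}.$$
Then
$$\xi(y)-\xi(x)-c_m=\sum_{j=0}^mW_{j,m}\big(O_j(z)-O_j(x,y)\big)^Tv_j .$$
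We bound the frames by Theorem 4.2 and (5.3), and the vectors by (5.4). Since $b-a-2d=-1$ and $K_j\ge10$,
$$|\xi(y)-\xi(x)-c_m|\le4\sqrt d\,\eta\,\rho_m(x,y)\sum_{j=0}^mK_{j,m}^{-1}\le\frac49\cdot\frac{10}9\,\rho_m(x,y)\le\frac12\,\rho_m(x,y).$$
Statement 3 follows. ∎

The elements of all levels therefore form a shape regular family. In particular, they can be refined by a Cartesian grid in the reference coordinates.

**Corollary 5.1.** *For every $\delta>0$, the set $S$ is a union of at most*
$$\Big(\frac{18\sqrt d\,\varepsilon}{\delta}+2\Big)^d\,d^{dn/2}\prod_{j<n}K_j^{4d^2/\alpha}$$
*sets, in each of which any two points satisfy $|x_j-y_j|\le\delta$ for $0\le j\le n$.*

*Proof.* Let $\Omega$ be an element of level $m<n$. By Theorem I, $\operatorname{diam}\xi(\Omega)\le\frac92\varepsilon$. Partition $\mathbb R^d$ into congruent cubes of diameter $\frac12\varepsilon K_m^{-b}$. The number of cubes meeting $\xi(\Omega)$ is at most
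$$\big(9\sqrt d\,K_m^b+2\big)^d\le\big(\sqrt d\,K_m^{b+1}\big)^d\le d^{d/2}K_m^{4d^2/\alpha}.$$
By statement 3, their preimages under $\xi$ are elements of level $m+1$.

Starting from $S$, we repeat this $n$ times. We then divide each element of level $n$ by cubes of diameter $\delta/4$. This costs the first factor in the bound, and statements 2 and 3 give $|x_j-y_j|\le4|\xi(x)-\xi(y)|\le\delta$. ∎

## 6 Distortion Metrics and Entropy Bounds

Corollary 5.1 measures the cost of refinement by the numbers $K_j$. We now bound them by the ***distortion metric***

$$\Delta_n(x)=\sum_{j=0}^{n-1}\Phi\big(Dg(x_j)\big)-\Phi\big(Dg^n(x)\big)\ \ge0 .$$

It compares the expansion available at the individual steps with the expansion achieved by their product.

### 6.1 Bounds on Covering Numbers

**Theorem 6.1.** *For every $x\in X$ and $n\ge1$, there are a permutation matrix $\Pi$ and integers $q_0,\dots,q_{n-1}\ge0$ with*
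$$\sum_{j<n}q_j\le\Delta_n(x)+d^2\log(2d),$$
*such that step $j$ of $(Dg(x_j))$, started from $\Pi$, is $3e^{q_j}$-regular.*

*Proof.* Let $M$ be the $2d\times d$ matrix with upper block $Dg^n(x)$ and lower block $I$. Its singular values are
$$s_k=\big(1+\sigma_k(Dg^n(x))^2\big)^{1/2}\ge\max\big(1,\sigma_k(Dg^n(x))\big).$$
We order its columns by pivoting [6]: at each stage, choose a column farthest from the span of those already chosen. Let $\Pi$ record this order.

Projecting away the span of the first $k-1$ chosen columns changes $M$ by a matrix of rank at most $k-1$. The projected matrix thus has norm at least $s_k$, so one of its columns has length at least $s_k/\sqrt d$. Hence the wedge product of the first $k$ columns of $M\Pi/\sqrt2$ has norm at least $(2d)^{-k/2}\exp\varphi_k(Dg^n(x))$.

Put $B_j=Dg(x_j)$ and
$$\gamma_{jk}=\varphi_k(B_j)-\log|(\wedge^k\hat B_j)\,\omega_k(O_j)|\ \ge0 .$$
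Since $\hat B_{n-1}\cdots\hat B_0O_0=M\Pi/\sqrt2$, repeated use of (4.2) gives
$$\sum_{j<n}\gamma_{jk}\le\sum_{j<n}\varphi_k(B_j)-\varphi_k(Dg^n(x))+\frac k2\log(2d).$$
Sum over $k$ and take $q_j=\lfloor\sum_k\gamma_{jk}\rfloor$. Then $e^{\gamma_{jk}}\le3e^{q_j}$ for all $k$, as required. ∎

> **Theorem II.** *Let $g$ be admissible, let $\varepsilon$ be chosen as in (5.1), and let $\delta>0$. There is a constant $C$, independent of $n$, $t$ and $S$, with the following property. Suppose that $S\subset X$ satisfies Cond. (S.1) and that $\Delta_n\le t$ on $S$. Then $S$ is a union of at most*
> $$C\exp\big(A(t+3n)\big)$$
> *sets, in each of which any two points satisfy $|x_j-y_j|\le\delta$ for $0\le j\le n$.*

*Proof.* Put $t'=t+d^2\log(2d)$. Sort the points of $S$ by the data $(\Pi,q_0,\dots,q_{n-1})$ of Theorem 6.1. The number of classes is at most
$$d!\binom{\lfloor t'\rfloor+n}{n}\le d!\,2^{t'+n}.$$
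Each class satisfies Cond. (S.2) with $K_j=12e^{q_j}$, and $\prod_jK_j\le12^ne^{t'}$. By Corollary 5.1, the total number of sets is at most a constant times
$$2^{t+n}\,d^{dn/2}\,\big(12^ne^{t}\big)^{4d^2/\alpha}.$$
In the logarithm of this expression, the coefficient of $t$ is $\log2+4d^2/\alpha\le A$. The coefficient of $n$ is $\log2+\frac d2\log d+\frac{4d^2}\alpha\log12\le3A$. ∎

The constant $A$ does not depend on $g$. We may therefore apply Theorem II to a high iterate of $f$, which makes the term $3n$ negligible.

### 6.2 Bounds on Entropy

Let $f$ be admissible. By Fact 1, there is a principal extension $\pi:(Y,\tilde f)\to(X_\infty,f)$, where $\tilde f$ is a homeomorphism and $Y$ is zero-dimensional. Fix partitions $\mathcal Q_k$ of $Y$ and functions $h_k$ as in Fact 2.

> **Theorem III.** *For every $N\ge1$ there is an index $l_N$ such that, for all $l\ge l_N$ and every $\tilde f$-invariant probability measure $\nu$ with projection $\mu=\pi_*\nu$,*
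> $$h(\nu)-h_l(\nu)\le A\left(\frac1N\int\Phi(Df^N)\,d\mu-\Psi(\mu)\right)+\frac{5A}N .$$

*Proof.* Apply Theorem II to $g=f^N$. Choose $l_N$ so that every cell of $\mathcal Q_{l_N}$ projects to a set of diameter at most $\varepsilon$, and let $l\ge l_N$. Every term in the desired inequality respects the ergodic decomposition of $\nu$. We may therefore assume that $\nu$, and hence $\mu$, is ergodic. Write
$$\Gamma=\int\Phi(Df^N)\,d\mu-N\Psi(\mu)\ge0 .$$

By Kingman's theorem, $\frac1n\Phi(Dg^n(x))\to N\Psi(\mu)$ for $\mu$-almost every $x$. The Birkhoff averages of $\Phi(Dg)$ under $g$ converge almost everywhere to a function with integral $\int\Phi(Df^N)\,d\mu$. On a set of positive measure, this function is at most its integral. On that set, $\lim\Delta_n/n\le\Gamma$.

Combining this with the Shannon–McMillan–Breiman theorem, we find a compact set $G\subset Y$ with $\nu(G)>0$ and an integer $n_0$ such that, for all $y\in G$ and $n\ge n_0$:

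* $\Delta_n(\pi y)\le n(\Gamma+1)$;
* the cell of $\bigvee_{i=0}^{nN}\tilde f^{-i}\mathcal Q_l$ containing $y$ has measure at least $\exp(-nNh_l(\nu)-n)$.

Thus $G$ meets at most $\exp(nNh_l(\nu)+n)$ such cells. The intersection of $G$ with any one of them projects to a set satisfying the hypotheses of Theorem II, with $t=n(\Gamma+1)$.

Given $\delta'>0$, choose $\delta$ so that $\delta$-close points of $X$ remain $\delta'/2$-close under $f^0,\dots,f^{N-1}$. Then $\pi(G)$ is covered by at most
$$C\exp\big(nNh_l(\nu)+n+An(\Gamma+4)\big)$$
balls of radius $\delta'$ in the metric $\max_{0\le i<nN}|f^ix-f^iy|$. Since $\mu(\pi(G))\ge\nu(G)>0$, Fact 3 gives
$$h(\mu)\le h_l(\nu)+\frac{A\Gamma}N+\frac{4A+1}N .$$
Finally, $h(\nu)=h(\mu)$ because $\pi$ is principal. ∎

> **Theorem IV.** *Every admissible map has a symbolic extension whose extension entropy function is $h+A\Psi$.*
>
> *In particular, let $f$ be a $C^r$ self-map of a closed Riemannian manifold of dimension $m\ge1$, with $r>1$. Then $f$ has a symbolic extension of topological entropy at most*
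> $$h_{\rm top}(f)+\frac{40\,m^4}{\min(1,r-1)}\,R(f),\qquad R(f)=\lim_{n\to\infty}\frac1n\log^+\max_x\|Df^n(x)\| .$$

*Proof.* For invariant measures $\nu$ on $Y$, define
$$E(\nu)=h(\nu)+A\Psi(\pi_*\nu).$$
This function is bounded and affine, and $E\ge h_k$ for each $k$. To apply Fact 2, we must show that $E-h_k$ is upper semicontinuous.

Fix $k$. For $l\ge k$, the difference $h_l-h_k$ is the infimum over $n$ of the normalized conditional entropies
$$\frac1nH_\nu\Big(\bigvee_{i<n}\tilde f^{-i}\mathcal Q_l\ \Big|\ \bigvee_{i<n}\tilde f^{-i}\mathcal Q_k\Big).$$
These are continuous in $\nu$, because the partitions are clopen. Hence $h_l-h_k$ is upper semicontinuous. With $l=\max(k,l_N)$, so is
$$u_N(\nu)=h_l(\nu)-h_k(\nu)+\frac AN\int\Phi(Df^N)\,d(\pi_*\nu)+\frac{5A}N .$$
Theorem III says that $E-h_k\le u_N$. On the other hand, $h_l\le h$ gives $\limsup_Nu_N\le E-h_k$ pointwise. Thus $E-h_k=\inf_Nu_N$, which is upper semicontinuous.

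Fact 2 now provides a symbolic extension of $(Y,\tilde f)$ with extension entropy function $E$. Its composition with $\pi$ is a symbolic extension of $(X,f)$. Every invariant measure $\mu$ on $X$ has an invariant lift to $Y$, and $E$ equals $h(\mu)+A\Psi(\mu)$ on each lift. This proves the first statement.

For the second, embed the manifold smoothly as $X\subset\mathbb R^{2m}$ by Whitney's theorem. The number $R(f)$ does not depend on the metric, so we use the induced one. Extend $f$ to a tubular neighborhood by composing with the nearest point projection. The extension is admissible, with $d=2m$ and $\alpha=\min(1,r-1)$.

At a point of $X$, the singular values of the derivative of its $n$th iterate are those of $Df^n$, followed by zeros. Hence $\Psi\le2m^2R(f)$, while $A=20m^2/\alpha$. The variational principle gives the stated bound. ∎

## 7 Examples

We give three short illustrations. They concern the choice of distortion metric, the case of continuous exponents, and the smoothness hypothesis.

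### 7.1 Distortion with Constant Jacobian

Let $d=2$, $\lambda>1$ and $B=\operatorname{diag}(\lambda,\lambda^{-1})$, and let $J$ be the rotation by a right angle. Along an orbit segment whose derivatives all equal $B$, the distortion metric vanishes.

Suppose instead that the derivatives are $p$ copies of $B$, then $J$, then $p$ more copies of $B$. Their product is $B^pJB^p=J$, so
$$\Delta_{2p+1}=4p\log\lambda .$$
The second pattern models a passage near a homoclinic tangency, which is the mechanism behind the examples of [17]. Every Jacobian determinant equals one in both patterns. As for curved meshes, the determinant alone does not detect the harmful distortion.

### 7.2 Maps with Continuous Exponents

Suppose that $\Psi$ is continuous on the invariant measures. The continuous functions $\frac1N\int\Phi(Df^N)\,d\mu$ decrease to $\Psi$ along $N=2^i$, and the convergence is uniform by Dini's theorem.

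Theorem III then shows that $h_l\to h$ uniformly. Hence $h-h_k$ is a uniform limit of the upper semicontinuous functions $h_l-h_k$, and Fact 2 applies with $E=h$. Such a map has a principal symbolic extension.

### 7.3 Failure in Class $C^1$

The Hölder condition enters in the proof of Theorem I. It converts the bound (5.2) on the size of an element into the bound (5.3) on the oscillation of its frames. The exponent $a$, and with it the constant $A$, tends to infinity as $\alpha\to0$.

The hypothesis $r>1$ cannot be replaced by $r=1$, since there are $C^1$ surface diffeomorphisms with no symbolic extension [17]. Already for interval maps, finite smoothness can force every symbolic extension to have entropy strictly larger than $h_{\rm top}(f)$ [5].

## 8 Conclusions

We have shown that every $C^r$ self-map of a closed manifold with $r>1$ has a symbolic extension. This proves the existence assertion of the Downarowicz–Newhouse conjecture in all dimensions. The main step was to organize nearby orbit segments into a shape regular family, whose refinement costs a fixed multiple of the distortion metric. Two questions remain.

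First, our bound does not improve beyond $r=2$, whereas the bounds in low dimensions [8, 16] carry a factor $1/(r-1)$. We have used only the first nontrivial scaled derivative bound. It is natural to ask whether the full hierarchy of such bounds from [12, 18], combined with Yomdin's method, yields this factor in every dimension.

Second, $\Psi$ involves all the partial sums of the positive exponents, because our frames follow a complete flag. We do not know whether $A\Psi$ can be replaced by $\frac1{r-1}\int\sum_i\chi_i^+\,d\mu$. By Ruelle's inequality [1], this would bound the entropy of the extension by $\frac r{r-1}\,m\,R(f)$.

## References

[1] D. Ruelle, An inequality for the entropy of differentiable maps, *Bol. Soc. Brasil. Mat.* 9 (1978).

[2] G. Benettin, L. Galgani, A. Giorgilli and J.-M. Strelcyn, Lyapunov characteristic exponents for smooth dynamical systems and for Hamiltonian systems; a method for computing all of them, *Meccanica* 15 (1980).

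[3] M. Boyle and T. Downarowicz, The entropy theory of symbolic extensions, *Invent. Math.* 156 (2004).

[4] M. Boyle, D. Fiebig and U. Fiebig, Residual entropy, conditional entropy and subshift covers, *Forum Math.* 14 (2002).

[5] D. Burguet, Examples of $C^r$ interval map with large symbolic extension entropy, *Discrete Contin. Dyn. Syst.* 26 (2010).

[6] P. Businger and G. H. Golub, Linear least squares solutions by Householder transformations, *Numer. Math.* 7 (1965).

[7] D. Burguet, $C^2$ surface diffeomorphisms have symbolic extensions, *Invent. Math.* 186 (2011).

[8] D. Burguet, Symbolic extensions in intermediate smoothness on surfaces, *Ann. Sci. Éc. Norm. Supér.* 45 (2012).

[9] D. Burguet and T. Fisher, Symbolic extensions for partially hyperbolic dynamical systems with 2-dimensional center bundle, *Discrete Contin. Dyn. Syst.* 33 (2013).

[10] D. Burguet and G. Liao, Symbolic extensions for 3-dimensional diffeomorphisms, *J. Anal. Math.* 145 (2021).

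[11] J. Buzzi, Intrinsic ergodicity of smooth interval maps, *Israel J. Math.* 100 (1997).

[12] P. G. Ciarlet and P.-A. Raviart, Interpolation theory over curved elements, with applications to finite element methods, *Comput. Methods Appl. Mech. Engrg.* 1 (1972).

[13] J. F. C. Kingman, The ergodic theory of subadditive stochastic processes, *J. Roy. Statist. Soc. Ser. B* 30 (1968).

[14] T. Downarowicz, *Entropy in Dynamical Systems*, Cambridge University Press, 2011.

[15] T. Downarowicz and D. Huczek, Faithful zero-dimensional principal extensions, *Studia Math.* 212 (2012).

[16] T. Downarowicz and A. Maass, Smooth interval maps have symbolic extensions: the antarctic theorem, *Invent. Math.* 176 (2009).

[17] T. Downarowicz and S. Newhouse, Symbolic extensions and smooth dynamical systems, *Invent. Math.* 160 (2005).

[18] L. Engvall and J. A. Evans, Mesh quality metrics for isogeometric Bernstein–Bézier discretizations, arXiv:1810.06975 (2018).

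[19] A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, *Publ. Math. IHÉS* 51 (1980).

[20] G. Liao, M. Viana and J. Yang, The entropy conjecture for diffeomorphisms away from tangencies, *J. Eur. Math. Soc.* 15 (2013).

[21] C. Luo and D. Yang, Upper semi-continuity of metric entropy for $C^{1,\alpha}$ diffeomorphisms, preprint (2025).

[22] G. J. Minty, Monotone (nonlinear) operators in Hilbert space, *Duke Math. J.* 29 (1962).

[23] S. Newhouse, Continuity properties of entropy, *Ann. of Math.* 129 (1989).

[24] Y. Yomdin, Volume growth and entropy, *Israel J. Math.* 57 (1987).
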